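\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\allowdisplaybreaks

\begin{document}

\title{\textbf{Formation of spacelike singularities for the Einstein-Scalar system}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pulse of gravitational and scalar radiation, of large amplitude $a$ and with no symmetry, is sent into Minkowski space from near past null infinity. Zhao, Hilditch and Valiente Kroon solved the Einstein-scalar equations for such data in the region $|u|\geq a/4$ and found a trapped surface. We continue the solution to the focusing surface $u^2=a\,h(v,\theta)$, where $h$ is a second primitive of the energy flux of the pulse. For an open and dense set of pulse profiles and all large $a$, we prove that there is a closed trapped surface whose entire causal future ends in a spacelike singularity, at which the scalar curvature blows up. The position of the singularity and its Kasner exponents are determined, to leading order, by an explicit plane-symmetric problem. The proof uses conformal field equations in which the conformal factor is an optical function.
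\end{abstract}

\section{Introduction}

The equations treated in this article are those of a self-gravitating massless scalar field in four dimensions,
\begin{equation}\label{ES}
R_{ab}=\nabla_a\varphi\nabla_b\varphi,\qquad \nabla^a\nabla_a\varphi=0,
\end{equation}
for a metric $g$ of signature $(-+++)$.

Penrose's theorem \cite{Pen} deduces geodesic incompleteness from a closed trapped surface, but it does not say why geodesics end. They may run into unbounded curvature, or they may reach a smooth Cauchy horizon, as in the Kerr solution. For spherically symmetric solutions of \eqref{ES}, Christodoulou \cite{Chr91} showed that the trapped region ends in a spacelike singularity. Its Kasner-like structure is described in \cite{WLi}.

Without symmetry, the formation of trapped surfaces from dispersed data was first proved by Christodoulou \cite{Chr09}, in vacuum. His short pulse method was developed in \cite{KR,KLR}, and scale-critical versions are due to An and Luk \cite{AL} and An \cite{An22}. For the system \eqref{ES}, Li and Liu \cite{LL} and An \cite{An24} produced trapped surfaces by perturbing spherical naked singularities. Zhao, Hilditch and Valiente Kroon \cite{ZHV} treated data near past null infinity, and Shen and Wan \cite{SW} treated charged scalar fields. In the normalisation used below, the existence region of \cite{An22,ZHV} is $|u|\geq a/4$, and that of \cite{AL} is $|u|\geq b\,a^{1/2}$ with $b$ a large constant. These results stop before the area of the spheres has been appreciably focused, and none of them reaches a singularity.

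Two works look further in the vacuum case. In the long version of \cite{RT}, Reiterer and Trubowitz outline an expansion about a two-dimensional limit, designed to continue the solution to a finite distance from the expected singularity. Jaffe \cite{Jaf} constructs a formal solution which, for certain data, has unbounded curvature. In cosmology, Fournodavlos, Rodnianski and Speck \cite{FRS} proved the stability of the subcritical Kasner singularities. Spatially localised versions were obtained in \cite{BO,BOZ,FG}. These theorems start from data already in the Kasner regime.

Here we prove that the data of \cite{ZHV} generically evolve into that regime, and hence into a curvature singularity. We know of no earlier result of this kind for dispersed data that are far from any symmetry.

\subsection{New insights}

\step{(1)} Stretch the sphere by the factor $a^{1/4}$ and bring past null infinity to a finite distance. Near each direction, the short pulse is then a small perturbation of a plane-symmetric solution. A two-dimensional limit of this kind appears in \cite{RT}. We show that one energy estimate controls the perturbation wherever the limit is regular.

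\step{(2)} We use the conformal method of Friedrich \cite{Fri}, which H\"ubner \cite{Hub} extended to scalar fields, with the optical function $a^{1/2}/|u|$ as conformal factor. A renormalised Hessian of the radiation field then closes the system. No elliptic estimates are needed.

\step{(3)} The limit solution is asymptotic to a Kasner solution at every point where its area element vanishes. We show that the rising front of a scalar pulse always gives positive Kasner exponents, which is the stable range. This condition does not depend on the size of the pulse, so an arbitrarily weak precursor suffices. The singularity is generic for this reason.

\subsection{Overview and main results}

For $v\leq0$ the spacetime is Minkowskian:
\[
g=-2\,du\,dv+\tfrac12(v-u)^2\mathring\gamma,\qquad\varphi=0,
\]
with $\mathring\gamma$ the unit round metric. The initial hypersurfaces are $\mathcal N_\star'=\{v=0,\ u_\infty\leq u<0\}$ and $\mathcal N_\star=\{u=u_\infty,\ 0\leq v\leq1\}$.

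A \emph{profile} is a smooth pair $(\Sigma,f)$ on $(-\infty,1]\times\mathbb S^2$ which vanishes for $v\leq0$. Here $f$ is a real function and $\Sigma(v,\theta)$ is a symmetric trace-free endomorphism of $T_\theta\mathbb S^2$. We write $|\Sigma|^2=\tr\Sigma^2$ and
\[
\|(\Sigma,f)\|=\sum_{j=0}^1\sup_v\|\partial_v^j(\Sigma,f)\|_{C^8(\mathbb S^2)}.
\]
Let $l=\partial_v$ be the affine generator of $\mathcal N_\star$, and identify its screen spaces by parallel transport. The free data are the shear and the derivative of the scalar field:
\begin{equation}\label{data}
\hat\chi=\frac{a^{1/2}}{|u_\infty|}\,\Sigma,\qquad l\varphi=\frac{a^{1/2}}{|u_\infty|}\,f,\qquad u_\infty\leq-\frac a4 .
\end{equation}
This is the setting of \cite{ZHV}, where fifteen angular derivatives are controlled in $L^2$. No constant below depends on $u_\infty$, so the data can be arbitrarily dispersed. We denote the maximal globally hyperbolic development by $\mathcal M$, and set
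\begin{gather*}
h(v,\theta)=\int_0^v(v-v')\big(|\Sigma|^2+f^2\big)(v',\theta)\,dv',\\
\mathbb D_\eta=\big\{(u,v,\theta):\ u_\infty\leq u<0,\ \ 0\leq v\leq1,\ \ u^2\geq a\,(h(v,\theta)+\eta)\big\}.
\end{gather*}
We shall work with the rescaled quantities
\[
\ve=a^{-1/4},\qquad x=\frac{a^{1/2}}{|u|},\qquad \hat g=a^{-1/2}x^2g .
\]
The \emph{stretched chart} at $\theta$ is a stereographic chart $y$ centred at $\theta$ in which
\[
\gamma_\ve:=\tfrac12\ve^{-2}\mathring\gamma=\big(1+\tfrac12\ve^2|y|^2\big)^{-2}|dy|^2 .
\]
Section~\ref{sec:model} associates to each $\theta$ a plane-symmetric \emph{model} $(\hat g^\theta,\varphi^\theta)$. It is independent of $a$ and depends only on $(\Sigma,f)(\cdot,\theta)$.

\begin{theorem}[\textbf{Existence up to the focusing surface}]\label{thm:exist}
Given $\mathcal I,\eta>0$ and $r\geq1$, there is $a_0$ with the following property. If $a\geq a_0$ and $\|(\Sigma,f)\|\leq\mathcal I$, then $\mathcal M$ contains a region with double null coordinates ranging over $\mathbb D_\eta$. In the stretched chart at any $\theta$,
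\begin{equation}\label{close}
|\partial^\alpha(\hat g-\hat g^\theta)|+\big|\partial^\alpha\big(x^{-1}(\varphi-\varphi^\theta)\big)\big|\leq C_\alpha\,a^{-1/4}\quad\text{on }\mathbb D_\eta\cap\{|y|\leq r\}
\end{equation}
for every multi-index $\alpha$ in $(x,v,y)$. The constant $C_\alpha$ depends on $\eta$, $r$ and finitely many derivatives of the profile.
\end{theorem}

\begin{theorem}[\textbf{Trapped surface formation}]\label{thm:trap}
Let $\|(\Sigma,f)\|\leq\mathcal I$ and $a\geq a_0(\mathcal I,\eta)$. In $\mathbb D_\eta$ the ingoing expansion of the spheres $\mathcal S_{u,v}$ is negative. The outgoing expansion is negative where $|u|\leq\frac a2(\partial_vh-\eta)$, and positive where $|u|\geq\frac a2(\partial_vh+\eta)$.
\end{theorem}

The lower bound assumed in \cite{ZHV} reads $\partial_vh(1,\cdot)\geq2$, so Theorem~\ref{thm:trap} recovers their trapped surface $\mathcal S_{-a/4,1}$.

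To state the main result we define, at points where $h>0$,
\[
\mathcal A[\phi](v,\theta)=\frac{\sqrt2}{\pi}\int_0^v\frac{\phi(v',\theta)\,dv'}{\sqrt{h(v,\theta)-h(v',\theta)}},\qquad A=\mathcal A[f],\qquad B=\mathcal A[|\Sigma|].
\]
Proposition~\ref{prop:blowup} attaches to such a point a number $q\in[0,B]$, the asymptotic velocity of the gravitational part of the model. If $\Sigma(\cdot,\theta)$ has constant polarisation, then $q=|\mathcal A[\Sigma]|$. Put
\begin{equation}\label{exponents}
p_1=\frac{A^2+q^2-1}{A^2+q^2+3},\qquad p_{2,3}=\frac{2(1\pm q)}{A^2+q^2+3}.
\end{equation}
We call $(v,\theta)$ \emph{subcritical} if these three numbers are positive, that is, if $q<1<A^2+q^2$. A sufficient condition, explicit in the data, is
\begin{equation}\label{crit}
B<1<|A| .
\end{equation}

\begin{theorem}[\textbf{Singularity formation}]\label{thm:sing}
Fix a profile, a compact set $\mathcal K\subset(0,1)\times\mathbb S^2$ of subcritical points, and $\delta>0$. For each sufficiently small $\eta>0$ there is $a_1$ such that, for $a\geq a_1$, the following hold at every point $P$ of
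\[
\mathcal T=\{u^2=a(h(v,\theta)+\eta),\ (v,\theta)\in\mathcal K\}\subset\mathcal M .
\]
\begin{itemize}
\item[(i)] Every future-inextendible causal curve in $\mathcal M$ from $P$ has length at most $\delta a^{1/4}$, and the scalar curvature tends to $-\infty$ along it.
\item[(ii)] On $J^+(P)$, the functions $v$ and $a^{-1/2}u$, extended by \eqref{uv}, differ from their values at $P$ by at most $\delta$.
\item[(iii)] The singularity is spacelike. More precisely, $J^+(P)$ is covered by coordinates $(\tau,y)$, with $\tau$ an affine function of $\varphi$, in which the singularity lies at $\tau=\infty$ and causal curves satisfy $|dy/d\tau|\leq Ce^{-c\tau}$ for some $c>0$.
\item[(iv)] Along each curve in (i), the principal curvatures of the level sets of $\varphi$, divided by their sum, have positive limits. These are within $\delta$ of the numbers \eqref{exponents} at some point of $\mathcal K$ within distance $\delta$ of $(v(P),\theta(P))$.
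\end{itemize}
If $\mathcal K=\{v_*\}\times\mathbb S^2$, then $\mathcal T$ is a closed trapped surface.
\end{theorem}

\begin{corollary}[\textbf{Generic collapse}]\label{cor:generic}
There is a set of profiles, open and dense in the $C^\infty$ topology, with the following property. For each profile in this set and all sufficiently large $a$, the development contains a closed trapped surface from which every future-inextendible causal curve has finite length and ends in a spacelike singularity with $R\to-\infty$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:sing} needs no lower bound on the flux in directions away from $\mathcal K$. Lemma~\ref{lem:front} gives pointwise conditions which imply \eqref{crit}. For example, let $(\Sigma,f)=e^{-1/v}(\Sigma_0(\theta),f_0(\theta))$ for $0<v\leq\frac12$, where $2|\Sigma_0|^2<f_0^2$, and let the rest of the profile be arbitrary. Then one can take $\mathcal K=[v_1,\frac12]\times\mathbb S^2$ for any $v_1\in(0,\frac12]$.
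\end{remark}

\begin{remark}
By (ii), the domain of Theorem~\ref{thm:exist} is sharp at subcritical points: $\eta$ cannot be taken negative there. We make no claim about the future boundary over the other points. In particular, Theorem~\ref{thm:sing} does not apply in vacuum, where $A=0$. We do not study the exterior region.
\end{remark}

\subsection{A heuristic argument}

This subsection is motivation only. Put $U=a^{-1/2}u$ and consider the metric $a^{-1/2}g$. Its spheres have radius of order $a^{1/4}|U|$, so angular derivatives drop out as $a\to\infty$. The area element $t$ of the limit obeys $\partial_U\partial_vt=0$. It equals $U^2$ at $v=0$, and the Raychaudhuri equation at $U=-\infty$ gives $\partial_v^2t=-|\Sigma|^2-f^2$. Hence
\[
t=U^2-h(v,\theta).
\]
Near $t=0$ the scalar field behaves like $-2^{-1/2}A\log t$. If the resulting Kasner exponents are positive, the neglected angular terms decay towards the singularity and never become relevant.

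\subsection{Outline of the article}

Section~\ref{sec:setting} fixes the gauge and derives the rescaled equations. Section~\ref{sec:model} constructs the models and finds their asymptotics. Theorems~\ref{thm:exist}, \ref{thm:trap} and~\ref{thm:sing} are proved in Sections~\ref{sec:energy}, \ref{sec:trap} and~\ref{sec:sing}, respectively.

\section{Geometric setting and the rescaled equations}\label{sec:setting}

\subsection{Local existence and gauge}

We use two standard facts about \eqref{ES}.
\begin{itemize}
\item Smooth characteristic data on two null hypersurfaces, meeting transversally in a compact spacelike surface, have a smooth development in a future neighbourhood of their union \cite{CCW}; see also \cite{Ren,Luk}.
\item Developments are unique and embed in the maximal one \cite{CBG}. In particular, $\mathcal M$ contains the development of any past-closed portion of the data, and of any acausal spacelike ball in $\mathcal M$.
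\end{itemize}
By uniqueness, the solution joins smoothly to the Minkowski region $v\leq0$.

The level sets of $u$ and $v$ are the null hypersurfaces issuing from the spheres of $\mathcal N_\star'$ and $\mathcal N_\star$. The angular coordinates are constant along the outgoing generators. In a region so foliated, $u$ and $v$ are non-decreasing along future causal curves, and therefore
\begin{equation}\label{uv}
u(P)=\sup_{J^-(P)\cap\mathcal N'_\star}u,\qquad v(P)=\sup_{J^-(P)\cap\mathcal N_\star}v .
\end{equation}
These formulae extend $u$ and $v$ to all of $\mathcal M$.

In the rest of this section, $\nabla$ and the position of indices refer to $\hat g$, and $\tilde\nabla$ is the connection of $g$. We write $x_a=\nabla_ax$, which is null. As in \cite{Ste,RT,ZHV}, we use a null tetrad of the form
\[
l=-\nabla x=Q\,\partial_v,\qquad n=\partial_x+C^i\partial_{y^i},\qquad m=m^i\partial_{y^i},
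\]
with $\hat g(l,n)=-1$, $\hat g(m,\bar m)=1$ and $\hat g(\nabla_lm,\bar m)=0$. The vector $l$ is also the geodesic generator $-\tilde\nabla u$ of $g$. On $\mathcal N_\star$ we have $Q=1$ and $x=x_0:=a^{1/2}/|u_\infty|\leq4\ve^2$. For $v\leq0$,
\begin{equation}\label{mink}
\hat g=-2\,dx\,dv+(1+\ve^2xv)^2\gamma_\ve ,
\end{equation}
and there we take $m$ to be a positive multiple of $\partial_{y^1}+i\partial_{y^2}$.

Let $\Gamma_{abc}=\hat g(\nabla_{e_a}e_b,e_c)$, where $e_a$ runs over the tetrad. Since $l$ is geodesic and $n$ is pregeodesic,
\begin{equation}\label{gauge}
\Gamma_{nnm}=0,\qquad \Gamma_{lbc}=0\quad\text{unless }\{b,c\}=\{n,m\}\text{ or }\{n,\bar m\}.
\end{equation}

\subsection{The renormalised variables}

Let $\hat C_{abcd}$ be the Weyl tensor of $\hat g$, and define
\[
\psi=\frac\varphi x,\quad \psi_a=\nabla_a\psi,\quad S_{ab}=\frac{\nabla_ax_b}{x},\quad H_{ab}=\nabla_a\psi_b+\psi S_{ab},\quad d_{abcd}=\frac{\hat C_{abcd}}{x}.
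\]
Because $x_a$ is null, $l^aS_{ab}=0$.

\begin{lemma}[\textbf{regularity at $x=0$}]\label{lem:reg}
For a solution of \eqref{ES}, the tensor $H$ is trace-free. Each of
\[
\hat R_{abcd},\qquad\nabla^ad_{abcd},\qquad\nabla_{[a}S_{b]c},\qquad\nabla_{[a}H_{b]c},\qquad\nabla^aH_{ab}
\]
is a universal polynomial in $x,x_a,\psi,\psi_a,S,H,d$, contracted with $\hat g$.
\end{lemma}

\begin{proof}
Put $\varphi_a=\nabla_a\varphi=\psi x_a+x\psi_a$. Then $\nabla_a\varphi_b=xH_{ab}+x_a\psi_b+x_b\psi_a$. The conformal change of connection gives
\begin{align}
\tilde\nabla_a\varphi_b&=\nabla_a\varphi_b+x^{-1}\big(x_a\varphi_b+x_b\varphi_a-\hat g_{ab}x^c\varphi_c\big)\nonumber\\
&=xH_{ab}+2x^{-1}x_a\varphi_b+2\psi_ax_b-\hat g_{ab}x^c\psi_c .\label{hess}
\end{align}
The trace of \eqref{hess} is $xH^a{}_a$, so the wave equation says that $H^a{}_a=0$.

The Schouten tensors of $g$ and $\hat g$ are
\[
\tilde L_{ab}=\tfrac12\varphi_a\varphi_b-\tfrac1{12}\hat g_{ab}\varphi^c\varphi_c,\qquad \hat L_{ab}=\tilde L_{ab}-S_{ab}.
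\]
Together with $\hat C=xd$, this proves the claim for $\hat R_{abcd}$.

By conformal covariance of the Bianchi identity, $\nabla^ad_{abcd}=2x^{-1}\tilde\nabla_{[c}\tilde L_{d]b}$. This tensor is trace-free. Up to pure trace terms $\hat g_{b[c}V_{d]}$, the tensor $2\tilde\nabla_{[c}\tilde L_{d]b}$ equals $(\tilde\nabla_b\varphi_{[c})\varphi_{d]}$. Insert \eqref{hess} here. The term containing $x^{-1}$ drops out, and $x_{[c}\varphi_{d]}=x\,x_{[c}\psi_{d]}$. Thus
\[
\nabla^ad_{abcd}=\text{trace-free part of }\big(H_{b[c}\varphi_{d]}+2\psi_bx_{[c}\psi_{d]}\big).
\]

The Bianchi identity of $\hat g$ reads $2\nabla_{[c}\hat L_{d]b}=x^ad_{abcd}+x\nabla^ad_{abcd}$. Since $\nabla\tilde L$ is polynomial, so is the curl of $S=\tilde L-\hat L$. The Ricci identity for $\psi_a$ then gives the curl of $H$. Its trace gives the divergence, because $H$ is trace-free.
\end{proof}

Our unknowns are $Q$, $m^i$, $C^i$, $\Gamma_{abc}$ and the tetrad components of $\psi,\psi_a,S,H,d$. We write $\simeq$ for equality up to a polynomial in $x$, the unknowns and their conjugates. Lemma~\ref{lem:reg} yields three groups of equations:
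\begin{gather}
l\phi\simeq0,\qquad \phi=m^i,\ C^i,\ \psi,\ \psi_a,\ S_{ab},\ \Gamma_{abc}\ \ \big(\{b,c\}\neq\{n,m\},\{n,\bar m\}\big),\label{T1}\\
n\phi\simeq0,\qquad \phi=Q,\ \Gamma_{anm},\label{T2}\\
n\phi_1\simeq m\phi_2,\qquad l\phi_2\simeq\bar m\phi_1.\label{T3}
\end{gather}
In \eqref{T3}, the pair $(\phi_1,\phi_2)$ is one of
\[
(d_k,d_{k+1})\ \ (0\leq k\leq3),\qquad (H_{lb},H_{\bar mb}),\qquad (H_{mb},H_{nb}),
\]
where $d_k$ are the Newman--Penrose components of $d$.

These equations arise as follows.
\begin{itemize}
\item For $m^i$, $C^i$ and $Q$, apply $[l,m]$ and $[l,n]$ to the coordinates.
\item For $\psi$ and $\psi_a$, use the definitions of $\psi_a$ and $H$.
\item For $\Gamma$, use \eqref{gauge} in the structure equation $e_a\Gamma_{bcd}\simeq e_b\Gamma_{acd}$.
\item For $S$, use the curl equation $lS_{ab}\simeq e_aS_{lb}=0$.
\item For $d$, \eqref{T3} is the Newman--Penrose form of the Bianchi identity.
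\item For $H$, combine the curl equation $e_aH_{cb}\simeq e_cH_{ab}$ with the divergence equation $lH_{nb}+nH_{lb}\simeq mH_{\bar mb}+\bar mH_{mb}$.
\end{itemize}

Let $W_1$ list the unknowns in \eqref{T2} and the first entries of the pairs. Let $W_2$ list those in \eqref{T1} and the second entries. Put $W=(W_1,W_2)$; repetitions in this list do no harm.

\subsection{Signatures and the constraint hierarchy}

We use a doubled form of An's signature \cite{An22}. Give $l$, $m$, $\bar m$, $n$ the signatures $0,1,1,2$. The signature of a component of $\psi,\psi_a,S,H$ is the sum over its indices. For $\Gamma$ and $d$ it is that sum minus $2$. The signatures of $Q,m^i,C^i$ are $0,0,1$.

By \eqref{gauge}, every non-zero unknown has a signature between $0$ and $4$. Those of signature zero are
\begin{equation}\label{zero}
Q,\quad m^i,\quad\psi,\quad\psi_l,\quad H_{ll},\quad d_0,\quad\chi ,
\end{equation}
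where $\chi$ is the outgoing null second fundamental form.

\begin{lemma}[\textbf{hierarchy}]\label{lem:hier}
On a level set of $x$ on which $mQ=0$, the unknowns of signature $1,2,3,4$ are determined successively from \eqref{zero} and their values at $v=0$ by linear ordinary differential equations along $l$. At signature $s$, the coefficients and sources are polynomials in $x$, the unknowns of lower signature, and the first $y$-derivatives of those of signature $s-1$.
\end{lemma}

\begin{proof}
Applying $[l,m]$ to $v$ gives $\Gamma_{lmn}=\Gamma_{mln}$, which eliminates $\Gamma_{lnm}$. The structure equation gives $l\Gamma_{anm}\simeq e_a\Gamma_{lnm}$ for $a=m,\bar m$. Every other unknown of positive signature has an $l$-equation in \eqref{T1} or \eqref{T3}.

The equations are invariant under the scaling
\[
(\hat g,l,m,n)\mapsto(c^2\hat g,\,l,\,c^{-1}m,\,c^{-2}n),
\]
with $x$ and $\psi$ fixed. They are therefore homogeneous in the signature, provided that $x_n$ is given signature $2$. Setting $x_n=1$ only lowers the signature of a monomial. So each monomial in the equation for an unknown of signature $s$ has signature at most $s$. If $s\geq1$, such a monomial contains at most one factor of signature $s$, and none of higher signature.
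\end{proof}

\section{The plane-symmetric models}\label{sec:model}

In this section $\theta$ is fixed and suppressed. Subscripts denote derivatives.

\subsection{Construction}

Put $U=-1/x$ and consider metrics
\begin{equation}\label{model}
g^\theta=-2e^{2M}dU\,dv+t\,\kappa_{ij}dy^idy^j,\qquad\kappa=\exp(2X),\qquad \hat g^\theta=x^2g^\theta.
\end{equation}
Here $X$ is symmetric and trace-free, and all functions depend only on $(U,v)$. The matrices $\kappa$, with the metric $\frac14\tr(\kappa^{-1}d\kappa)^2$, form a hyperbolic plane $\mathbb H$ on which $X$ is a normal coordinate. We regard $\Phi=(X,\varphi^\theta)$ as a map into $\mathbb H\times\mathbb R$, with covariant derivative $D$. The system \eqref{ES} reduces to the usual equations for colliding plane waves:
\begin{gather}
t_{Uv}=0,\qquad 2tD_U\Phi_v+t_U\Phi_v+t_v\Phi_U=0,\label{wm}\\
\mathcal C_U:=t_{UU}-\frac{t_U^2}{2t}-2M_Ut_U+t|\Phi_U|^2=0,\qquad\mathcal C_v=0,\label{con}\\
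\mathcal E:=2M_{Uv}-\frac{t_Ut_v}{2t^2}+\langle\Phi_U,\Phi_v\rangle=0.\nonumber
\end{gather}
The expression $\mathcal C_v$ is $\mathcal C_U$ with $U$ replaced by $v$. We take
\[
t=U^2-h(v),\qquad \omega=x^2t=1-x^2h,\qquad\Phi=x\Psi .
\]

\begin{proposition}\label{prop:model}
There is a solution which is smooth on $\{x\geq0,\ v\leq1,\ \omega>0\}$ and satisfies
\[
\Psi=M=0\ \text{ for }v\leq0,\qquad \Psi_v=(\Sigma,f),\ \ M=0\ \text{ at }x=0 .
\]
It depends smoothly on $\theta$, and continuously on the profile. Its list of unknowns $W^\theta$ is smooth up to $x=0$. On $\{x^2(h+\eta)\leq1\}$, the quantities $W^\theta$, $\partial_xW^\theta$ and $1/Q$ are bounded in terms of $\|(\Sigma,f)\|$ and $\eta$.
\end{proposition}

\begin{proof}
\step{Step 1: the wave map.} Let $\mathsf\Gamma$ denote the Christoffel symbols of the target. The second equation in \eqref{wm} becomes
\begin{equation}\label{goursat}
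\Psi_{xv}=\frac x\omega\Big(h\Psi_v+\frac12h_v\Phi_x\Big)-\mathsf\Gamma(\Phi)(\Phi_x,\Psi_v),\qquad\Phi_x=\Psi+x\Psi_x .
\end{equation}
This is a semilinear Goursat problem which is regular at $x=0$. Its solution continues smoothly for as long as the first derivatives stay bounded. The vectors $\mathsf a=\omega^{1/2}\Psi_v$ and $\mathsf b=\omega^{1/2}\Phi_x$ satisfy
\begin{equation}\label{ab}
D_x\mathsf a=\frac{xh_v}{2\omega}\,\mathsf b,\qquad D_v\mathsf b=\frac1\omega\,\mathsf a,\qquad \mathsf a|_{x=0}=(\Sigma,f),\qquad\mathsf b|_{v=0}=0 .
\end{equation}
On $\{x^2(h+\eta)\leq1\}$ we have $\omega\geq\eta/(h+\eta)$, so Gr\"onwall's inequality bounds $|\mathsf a|$ and $|\mathsf b|$. Hence $\Phi$ stays in a compact set, and $\Psi_v$ and $\Psi$ are bounded. Equation \eqref{goursat} then bounds $\Psi_{xv}$ and $\Psi_x$. Its $v$-derivative is linear in $\Psi_{vv}$, which is therefore bounded too.

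\step{Step 2: the remaining equations.} Define $M$ by $\mathcal C_U=0$, that is, by
\[
M_x=\frac x4\Big(\frac{2h}\omega-\omega|\Phi_x|^2\Big),\qquad M|_{x=0}=0 .
\]
Then $M$ and $M_v$ are $O(x^2)$. From \eqref{wm} one computes
\[
\partial_v\mathcal C_U=-t_U\mathcal E,\qquad\partial_U\mathcal C_v=-t_v\mathcal E .
\]
Since $t_U\neq0$, we get $\mathcal E=0$, and $\mathcal C_v$ is independent of $U$. Its limit at $x=0$ is $-h_{vv}+|\Sigma|^2+f^2=0$.

\step{Step 3: the unknowns.} We have $Q=e^{-2M}$, and the tensor $\chi/x=\frac{Q}{2x}(\omega\kappa)^{-1}\partial_v(\omega\kappa)$ is smooth and equals $\Sigma$ at $x=0$. The trace-free part of the Riccati equation is
\begin{equation}\label{riccati}
d(\cdot,l,\cdot,l)=-l(\hat\chi/x)-(\tr\chi)\,\hat\chi/x .
\end{equation}
Also $lm=-\chi(m)$ and $H_{ll}=l(l\psi)$. So the unknowns \eqref{zero} are smooth up to $x=0$, with the stated bounds. Lemma~\ref{lem:hier} applies on every level set of $x$ and gives the same for the other unknowns. Finally, \eqref{T2} and \eqref{T3} bound $\partial_xW_1^\theta$. The $x$-derivative of the $l$-equations is then a linear equation which bounds $\partial_xW_2^\theta$.
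\end{proof}

\subsection{Asymptotics at the focusing curve}

Fix $v_*<1$ with $h(v_*)>0$. Since $h$ is convex, $h_v(v_*)>0$. Near the point $t=0$, $v=v_*$, we use the null coordinates $\xi=U^2$ and $\zeta=h(v)$, and put
\[
t=\xi-\zeta,\qquad z=\xi+\zeta-2h(v_*).
\]
The future is the direction of decreasing $t$. The metric is $e^{2\Lambda}(-dt^2+dz^2)+t\kappa$, and \eqref{con} becomes
\begin{equation}\label{Lambda}
2\Lambda_\xi=-\frac1{2t}+t|\Phi_\xi|^2,\qquad -2\Lambda_\zeta=-\frac1{2t}+t|\Phi_\zeta|^2 .
\end{equation}
The use of Abel transforms in the next lemma is classical for colliding waves \cite{Sze,Yur}.

\begin{lemma}\label{lem:abel}
As $(t,z)\to(0,0)$, both $-t\varphi^\theta_\xi$ and $t\varphi^\theta_\zeta$ tend to $A(v_*)/\sqrt2$. The upper limits of $t|X_\xi|$ and $t|X_\zeta|$ are at most $B(v_*)/\sqrt2$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{kernel}
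\varphi^\theta=\int_0^vG\,f(v')\,dv',\qquad G=\frac2\pi\int_0^{\pi/2}\varrho^{-1/2}d\vartheta,\qquad\varrho=t+\big(\zeta-h(v')\big)\cos^2\vartheta .
\end{equation}
A direct computation gives
\[
(2t\partial_\xi\partial_\zeta+\partial_\zeta-\partial_\xi)\varrho^{-1/2}=\tfrac12\partial_\vartheta\big(\varrho^{-3/2}\sin\vartheta\cos\vartheta\big).
\]
So $G$ solves the linear equation in \eqref{wm}. The boundary term at $v'=v$ is $(2t\partial_\xi+1)t^{-1/2}f=0$. Also $G/x\to1$ as $x\to0$. This proves \eqref{kernel}.

For $\zeta>h(v')$, both $-tG_\xi$ and $tG_\zeta$ lie between $0$ and $\frac12(\zeta-h(v'))^{-1/2}$. As $t\to0$ they tend to $\frac1\pi(\zeta-h(v'))^{-1/2}$. Convexity gives
\begin{equation}\label{convex}
h(v)-h(v')\geq h(v)\,(v-v')/v ,
\end{equation}
so dominated convergence applies. The boundary term in $t\varphi^\theta_\zeta$ is $t^{1/2}f/h_v$, which tends to zero. This proves the first statement.

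Let $\tilde\varphi$ be given by \eqref{kernel} with $|\Sigma|$ in place of $f$. The $\mathbb H$-components of $\mathsf a$ and $\mathsf b$ satisfy \eqref{ab}, whose coefficients are non-negative. Comparison of the corresponding integral equations gives $|X_x|\leq\tilde\varphi_x$ and $|X_v|\leq\tilde\varphi_v$. The second statement follows from the first, applied to $\tilde\varphi$.
\end{proof}

The existence of an asymptotic velocity for equations of Gowdy type is due to Ringstr\"om \cite{Rin}. We need smooth convergence on regions much wider than the past of the singular point, and we prove this directly.

\begin{proposition}[\textbf{Kasner limit}]\label{prop:blowup}
There are $q\in[0,B(v_*)]$, sequences $\lambda_j\to0$ and $\ell_j\to0$, and linear changes $y\mapsto y'$, with the following property. In the coordinates $(t',z',y')$, where $(t,z)=\lambda_j(t',z')$, the pair $(\ell_j^{-2}g^\theta,\varphi^\theta-\mathrm{const}_j)$ converges smoothly on compact subsets of $\{t'>0\}$ to
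\begin{equation}\label{kasner}
t'^{\,(A^2+q^2-1)/2}(-dt'^2+dz'^2)+t'^{\,1+q}dy_1'^2+t'^{\,1-q}dy_2'^2,\qquad-\frac A{\sqrt2}\log t' .
\end{equation}
This is the Kasner solution with exponents \eqref{exponents}.
\end{proposition}

\begin{proof}
Put $V_-=-tX_\xi$ and $V_+=tX_\zeta$. Equation \eqref{wm} reads
\begin{equation}\label{V}
D_\zeta(t^{-1/2}V_-)=\tfrac12t^{-3/2}V_+,\qquad -D_\xi(t^{-1/2}V_+)=\tfrac12t^{-3/2}V_- .
\end{equation}
By Lemma~\ref{lem:abel}, $V_\pm$ are bounded on a small region $\{0<t\leq t_1,\ |z|\leq t_1+t\}$.

\step{Step 1: scale-invariant bounds.} We show by induction that $|D^kV_\pm|\leq C_kt^{-k}$ on this region. Commuting derivatives produces curvature terms of lower order and of the same scaling. A $k$-th derivative of $V_-$ which contains $D_\zeta$ is therefore controlled by \eqref{V}, and so is a $k$-th derivative of $V_+$ which contains $D_\xi$.

Now apply $D_\xi^k$ to the first equation. It follows that $D_\zeta D_\xi^k(t^{-1/2}V_-)=O(t^{-k-3/2})$. Integration from $t=t_1$ gives the bound for $D_\xi^kV_-$. The bound for $D_\zeta^kV_+$ is symmetric. The same argument applies to $\varphi^\theta$.

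\step{Step 2: the limit.} Integrate \eqref{V} along the appropriate null rays, identifying vectors by parallel transport. For $t<T$ this gives
\begin{equation}\label{average}
V_\mp(t)=\sqrt{\frac tT}\;V_\mp(T)+\int_t^T\frac{\sqrt t}{2s^{3/2}}\,V_\pm(s)\,ds .
\end{equation}
The weights on the right add up to $1$. Hence
\[
\mu(t)=\max_{|z|\leq t}\max(|V_-|,|V_+|)
\]
is non-decreasing in $t$. Define $q=\sqrt2\lim_{t\to0}\mu(t)$. By Lemma~\ref{lem:abel}, $q\leq B(v_*)$.

Rescale $(t,z)$ by $\lambda$, and compose with an isometry of the target which sends $\Phi(\lambda,0)$ to the origin. By Step~1, a subsequence converges smoothly on compact subsets of $\{t>0\}$. The limit satisfies the bounds of Step~1 on the whole half-plane. It also has $\mu\equiv q/\sqrt2$ and scalar part $-2^{-1/2}A\log t$. For the next two steps we work with this limit.

\step{Step 3: homogeneity in $|z|\leq t$.} Take a point at which $\mu(t_0)$ is attained, say by $|V_-|$, and let $T\to\infty$ in \eqref{average}. Euclidean balls are strictly convex. So along the past ray from this point, $V_+$ is the parallel transport of $V_-(t_0)$ and has maximal length.

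Repeat the argument from each point of that ray, along the rays of the other family. This shows that $|V_-|$ is maximal in the whole past cone of the original point. The same argument then gives $V_+=V_-$ at each point of that cone. Letting $t_0\to0$, we obtain $tX_z=\frac12(V_+-V_-)=0$ on $|z|\leq t$.

\step{Step 4: homogeneity everywhere.} Put $Y_0=tX_z$ and $Y_\pm=tD_zV_\pm$. Differentiating \eqref{V} in $z$ gives
\[
|tD_\zeta Y_0|+|tD_\zeta Y_-|+|tD_\xi Y_+|\leq C|Y|,\qquad Y=(Y_0,Y_-,Y_+).
\]
Fix $c>0$ and let $\mathcal Y(t)=\sup_{|z|\leq t+c}|Y|$. By Gr\"onwall's inequality, $\mathcal Y(t)\leq C(T/t)^C\mathcal Y(T)$.

Step~3 shows that $Y$ vanishes on $|z|\leq T$ at time $T$. Taylor's formula and Step~1 then give $\mathcal Y(T)\leq C_k(c/T)^k$ for every $k$. Letting $T\to\infty$ with $k>C$, we conclude that $Y=0$.

\step{Step 5: the metric.} The limit $X$ is now a geodesic, run at speed $q/\sqrt2$ in $\log t$. After a rotation, $\kappa=\diag(t^q,t^{-q})$. Isometries of $\mathbb H$ are realised by linear changes of $y$. Take $\ell_j=\lambda_je^{\Lambda(\lambda_j,0)}$ and scale $y$ accordingly. Then \eqref{Lambda} gives \eqref{kasner}. It also gives $2\Lambda_t\geq-1/(2t)$, whence $\ell_j\leq C\lambda_j^{3/4}\to0$.
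\end{proof}

For constant polarisation, $X$ stays on a line through the origin and solves the linear equation. Lemma~\ref{lem:abel} then gives $q=|\mathcal A[\Sigma]|$.

\subsection{Subcritical points}

\begin{lemma}[\textbf{the front of a pulse}]\label{lem:front}
Let $F=(|\Sigma|^2+f^2)^{1/2}$ and suppose that $h(v)>0$. Then \eqref{crit} holds at $v$ if either of the following holds on $[0,v]$:
\begin{itemize}
\item[(a)] $\Sigma=0$ and $|f|$ is non-decreasing;
\item[(b)] $F$ is convex and log-concave, and $2|\Sigma|^2<f^2$ wherever $F>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write primes for $v$-derivatives, so that $h''=F^2$. Using $s=h$ as the variable of integration,
\begin{equation}\label{mean}
\mathcal A[F](v)=\frac1\pi\int_0^{h(v)}\Big(\frac{2hh''}{h'^2}\Big)^{1/2}\frac{ds}{\sqrt{s(h(v)-s)}} .
\end{equation}
This is an average with respect to a probability measure. In both cases $F$ is non-decreasing and $f$ has one sign.

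In case (a), $h'^2=2\int h'h''<2hh''$ wherever $h>0$. The inequality is strict because $h''$ starts from zero. So $|A|=\mathcal A[F]>1$, while $B=0$.

In case (b), convexity gives $h'=\int F^2\geq F^3/(3F')$. This says that $h'^{2/3}/h''$ is non-increasing. Therefore
\[
h=\int\frac{h'^{2/3}}{h''}\,h'^{1/3}h''\geq\frac34\,\frac{h'^2}{h''}.
\]
Primitives of log-concave functions are log-concave, so also $hh''\leq h'^2$. By \eqref{mean}, $\sqrt{3/2}\leq\mathcal A[F]\leq\sqrt2$. Since $|f|>\sqrt{2/3}\,F$ and $|\Sigma|<F/\sqrt3$ where $F>0$, we get $|A|>1$ and $B<\sqrt{2/3}$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

In the stretched chart at $\theta$, put $Z=W-W^\theta$, and split it as $Z=(Z_1,Z_2)$. Call a constant \emph{basic} if it depends only on $\mathcal I$, $\eta$ and the radius in $y$ under consideration. Other constants may also depend on finitely many derivatives of the profile.

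\subsection{Estimates for the data}

\begin{lemma}\label{lem:data}
On $\mathcal N_\star$ and on $\mathcal N'_\star\cap\mathbb D_\eta$, for bounded $y$, the function $Z$ and all its tangential derivatives are $O(\ve)$. For derivatives of order at most four in $y$ alone, the constant is basic.
\end{lemma}

\begin{proof}
On $v=0$ we use \eqref{mink}. There $d=0$ and $S=-\ve^2\gamma_\ve$. So $W$ is a smooth function of $(\ve,x,y)$ up to $x=0$, and it equals $W^\theta$ at $\ve=0$.

On $\mathcal N_\star$ we have
\[
Q=1,\qquad\psi=\int_0^vf,\qquad\psi_l=f,\qquad H_{ll}=\partial_vf,\qquad\hat\chi=x_0\Sigma .
\]
The Raychaudhuri equation is
\[
\partial_v\tr\chi=-\tfrac12(\tr\chi)^2-x_0^2(|\Sigma|^2+f^2),\qquad\tr\chi|_{v=0}=2\ve^2x_0 .
\]
For large $a$ it has a regular solution, of size $O(\ve^4)$ together with its derivatives. We find $m^i$ from $lm=-\chi(m)$, and $d_0$ from \eqref{riccati}.

In the stretched chart, the profile differs from its value at $y=0$ by $O(\ve)$. So the unknowns \eqref{zero} differ by $O(\ve)$ from those of $W^\theta|_{x=0}$, with a basic constant in $C^8_y$. By Lemma~\ref{lem:hier}, the same is true of the unknowns of signature $s$ in $C_y^{8-s}$. It is also true of all higher derivatives, with constants that need not be basic. Finally, $W^\theta|_{x=x_0}-W^\theta|_{x=0}=O(x_0)$ by Proposition~\ref{prop:model}.
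\end{proof}

\subsection{Existence on rectangles}

\begin{proposition}\label{prop:rect}
Given $\mathcal I,\eta,r$, the following holds for large $a$. Suppose that $\|(\Sigma,f)\|\leq\mathcal I$ and that $x_1^2(h(v_1,\theta)+\eta)\leq1$ for all $\theta$. Then the solution exists on $[x_0,x_1]\times[0,v_1]\times\mathbb S^2$. In each stretched chart, $\partial^\alpha Z=O(\ve)$ on $|y|\leq r$ for all $\alpha$, and the constant is basic for $\alpha=0$.
\end{proposition}

\begin{proof}
Suppose that the solution exists for $x<x_*$, where $x_*\leq x_1$. Fix a chart and consider the discs
\[
\mathcal B_{x,v}=\{|y|\leq r+c_*(x_1-x+v_1-v)\}.
\]
Make the bootstrap assumption $\|Z\|_{H^3(\mathcal B_{x,v})}\leq c_0$. The basic constant $c_0$ is chosen so that this implies $\|Z\|_{C^1}\leq1$ and $Q\geq Q^\theta/2$. Then $W$ and $1/Q$ have basic bounds which do not involve $c_*$, and we fix $c_*$ large in terms of them. By Lemma~\ref{lem:data}, the assumption holds at $x=x_0$.

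\step{Step 1: the energy inequality.} Divide the $l$-equations by $Q$ and subtract the equations of the model. Apply $\partial_y^\alpha$ with $|\alpha|\leq k$. The model does not depend on $y$, so a pair $(\phi_1,\phi_2)$ of entries of $\partial_y^\alpha Z$ satisfies
\begin{equation}\label{pair}
n\phi_1-m\phi_2=\mathsf r_1,\qquad\partial_v\phi_2-Q^{-1}\bar m\phi_1=\mathsf r_2 .
\end{equation}
The unpaired entries satisfy one of these equations, without the $m$ or $\bar m$ term. The Moser estimates give $\|\mathsf r_i\|_{L^2}\leq C_k\|Z\|_{H^k}$ on each disc.

From \eqref{pair},
\[
Q^{-1}n|\phi_1|^2+\partial_v|\phi_2|^2-2Q^{-1}\operatorname{Re}\,m(\bar\phi_1\phi_2)=2\operatorname{Re}\big(Q^{-1}\bar\phi_1\mathsf r_1+\bar\phi_2\mathsf r_2\big).
\]
We integrate this over $\mathcal B_{x,v}$. The $y$-derivatives of the coefficients are bounded, and \eqref{T2} bounds $\partial_xQ$. The boundary terms have a favourable sign, because $c_*$ is large. Thus the energies
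\[
\mathcal E_{1,k}=\sum_{|\alpha|\leq k}\int_{\mathcal B_{x,v}}Q^{-1}|\partial_y^\alpha Z_1|^2,\qquad\mathcal E_{2,k}=\sum_{|\alpha|\leq k}\int_{\mathcal B_{x,v}}|\partial_y^\alpha Z_2|^2
\]
satisfy
\[
\partial_x\mathcal E_{1,k}+\partial_v\mathcal E_{2,k}\leq C_k(\mathcal E_{1,k}+\mathcal E_{2,k}).
\]
Multiply by $e^{-C_k(x+v)}$, integrate over $[x_0,x]\times[0,v]$, and use Lemma~\ref{lem:data}. This gives
\begin{equation}\label{flux}
\int_0^v\mathcal E_{1,k}(x,v')\,dv'+\int_{x_0}^x\mathcal E_{2,k}(x',v)\,dx'\leq C_k\ve^2 .
\end{equation}

\step{Step 2: estimates on the discs.} Treat the two equations in \eqref{pair} separately, as transport equations. Then
\[
\partial_x\mathcal E_{1,k-1}\leq C_k(\mathcal E_{1,k-1}+\mathcal E_{2,k}),\qquad\partial_v\mathcal E_{2,k-1}\leq C_k(\mathcal E_{2,k-1}+\mathcal E_{1,k}).
\]
With \eqref{flux}, we obtain $\|Z\|_{H^{k-1}(\mathcal B_{x,v})}\leq C_k\ve$. For $k=4$ the constant is basic, so the bootstrap assumption is improved when $a$ is large. The estimate then holds for every $k$, with no further restriction on $a$.

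\step{Step 3: derivatives in $x$ and $v$.} Suppose that all derivatives of $Z$ of order at most $j$ in $(x,v)$, and of any order in $y$, are $O(\ve)$. The equations express $\partial_xZ_1$ and $\partial_vZ_2$ through $Z$ and $\partial_yZ$. At order $j+1$ it therefore remains to estimate $\partial_v^{j+1}Z_1$ and $\partial_x^{j+1}Z_2$.

Differentiating the equations gives a linear transport equation along $n$ for the first, and along $\partial_v$ for the second. The sources have already been estimated, and the data are covered by Lemma~\ref{lem:data}. The same holds after successive differentiation in $y$. This completes the induction.

\step{Step 4: continuation.} The estimates hold in every chart. So the metric and the scalar field extend smoothly to $x=x_*$, and the metric is non-degenerate there. Local existence, with data on $\{x=x_*\}\cup\{v=0\}$, continues the solution and the foliation to larger $x$. Hence the solution reaches $x=x_1$.
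\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}

Let $P=(x_1,v_1,\theta_1)\in\mathbb D_\eta$. Choose an angle $\vartheta_0(\mathcal I,\eta)$ such that $h(v,\cdot)$ varies by less than $\eta/4$ on caps of radius $2\vartheta_0$. Multiply the profile by a cut-off on $\mathbb S^2$ with values in $[0,1]$, which equals $1$ within distance $\vartheta_0$ of $\theta_1$ and vanishes beyond distance $2\vartheta_0$.

The new profile has norm at most $C(\mathcal I,\eta)$. Its function $h$ is at most $h(v_1,\theta_1)+\eta/4$ for $v\leq v_1$, in every direction. Proposition~\ref{prop:rect}, with $\eta/2$ in place of $\eta$, therefore solves the modified problem on a rectangle which contains a neighbourhood of $P$.

In that solution, causal curves satisfy $|dy|\leq C(dx+dv)$ in the stretched charts. They therefore move through an angle $O(\ve)$. For large $a$, the past of the points at angular distance less than $\vartheta_0/2$ from $\theta_1$ meets only unmodified data. This part of the solution embeds in $\mathcal M$, and \eqref{close} holds on it.

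The coordinates of an embedded point are intrinsic to $\mathcal M$. Indeed, $u$ and $v$ are given by \eqref{uv}, and $\theta$ is the starting point of the unique causal curve from $\mathcal S_{u,0}$ to the point. By uniqueness, the embeddings for different $P$ agree on overlaps. Together they define an embedding of $\mathbb D_\eta$. \qed

\section{Trapped surface formation}\label{sec:trap}

We prove Theorem~\ref{thm:trap}. Each point of $\mathbb D_\eta$ is estimated in the chart centred at its own direction, and all constants are basic.

The expansion of $n$ with respect to $g$ is its expansion with respect to $\hat g$ minus $2/x$. It equals $-2/(x\omega)+O(\ve)$, which is negative because $x\leq\eta^{-1/2}$.

On the screen we have $\chi=-xS$. Propositions~\ref{prop:model} and~\ref{prop:rect} give
\[
S=-\Sigma+O(\ve+x),\qquad\psi_l=f+O(\ve+x),\qquad Q=1+O(\ve+x).
\]
The Raychaudhuri equation $Q\,\partial_v\tr\chi=-x^2(|S|^2+\psi_l^2)$ then integrates to
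\[
\tr\chi=\frac2{|u|}-\frac a{u^2}\big(h_v+O(\ve+x)\big).
\]
This proves both statements about the outgoing expansion when $x$ is at most a small basic constant $c$. That range includes $|u|\geq a\eta/2$ once $a$ is large.

If $x\geq c$ and $h_v\geq\eta$, then $\tr\chi=-Q^\theta x^2h_v/\omega+O(\ve)$. This is negative for large $a$, which covers the remaining case. \qed

\section{Singularity formation}\label{sec:sing}

\subsection{Localised stability of the Kasner singularity}

The next proposition is a version of the theorem of Beyer, Oliynyk and Zheng \cite{BOZ}. We include a short proof of the form that we need. The choice of $\varphi$ as time comes from \cite{BO,BOZ}, and the interpolation scheme comes from \cite{FRS}.

Fix $p_1,p_2,p_3>0$ with $\sum p_I=1$, and put $\beta=(1-\sum p_I^2)^{1/2}$. Let $\mathcal B\subset\mathcal M$ be an acausal spacelike closed ball in a regular level set of $\varphi$, with coordinates $|y|\leq1$. Let $\tau=\pm(\varphi-\varphi|_{\mathcal B})/\beta$, with the sign chosen so that $\tau$ increases to the future. Propagate $y$ along the normals to the level sets, so that
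\[
g=-N^2d\tau^2+\bar g,\qquad\partial_\tau\bar g=-2Nk .
\]
Take a $\bar g$-orthonormal frame with $\partial_\tau e_I=Nk_{IJ}e_J$. With $\bar\nabla$ the connection of $\bar g$, define
\begin{gather*}
E_I=Ne_I,\qquad K_{IJ}=Nk_{IJ},\qquad\gamma_{IJL}=N\bar g(\bar\nabla_{e_I}e_J,e_L),\\
\nu_I=E_I\log N,\qquad V_J=\gamma_{LJL}+\nu_J,\qquad Y=(K-\diag p,\ \gamma,\ V,\ E).
\end{gather*}
Repeated indices are summed, and $E$ stands for the coordinate components of the $E_I$. The list $Y$ is unchanged when $g$ is multiplied by a constant.

\begin{proposition}\label{prop:stab}
Let $\sigma=\frac12\min p_I$. There are $k$, $\delta_0$ and $C$, depending only on the $p_I$, such that the following holds. If $\|Y\|_{H^k(\mathcal B)}\leq\delta_1\leq\delta_0$, then the coordinates cover the region
\[
\mathcal C=\{\tau\geq0,\ |y|\leq\tfrac12(1+e^{-\sigma\tau})\}\subset D^+(\mathcal B).
\]
On $\mathcal C$,
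\[
|K-\diag p|\leq C\delta_1,\qquad|\partial_\tau K|+|E|\leq C\delta_1e^{-2\sigma\tau},\qquad N\leq e^{-\tau/2}\max_{\mathcal B}N .
\]
\end{proposition}

\begin{proof}
\step{Step 1: the equations.} Since $\tau$ is harmonic, $\partial_\tau\log N=-\tr K$. The spacetime Ricci tensor vanishes on vectors tangent to the slices. So the evolution equation and the momentum constraint are
\[
\partial_\tau K_{IJ}=N^2\bar R_{IJ}-N\bar\nabla_I\bar\nabla_JN,\qquad\bar\nabla_Ik_{IJ}=\bar\nabla_J\tr k .
\]
Let $\approx$ denote equality up to a quadratic form in $(K,\gamma,V)$. Using the variation formula for the connection, we obtain
\begin{equation}\label{sym}
\partial_\tau K_{IJ}\approx E_L\gamma_{IJL}-E_IV_J,\qquad
\partial_\tau\gamma_{IJL}\approx E_LK_{IJ}-E_JK_{IL},\qquad
\partial_\tau V_J\approx-E_IK_{IJ}.
\end{equation}
The last equation follows from $\partial_\tau\nu_J\approx-E_J\tr K$ and the constraint $E_IK_{IJ}\approx E_J\tr K$. In the first equation, the omitted terms are quadratic in $(\gamma,V)$ alone.

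Put $\Theta=(\tr K)\,\mathrm{Id}-K$ and $[E_I,E_J]=c_{IJL}E_L$. The variables $(c,\nu)$ and $(\gamma,V)$ are related by a constant invertible linear map. We have
\begin{align}
\partial_\tau E_I&=-\Theta_{IJ}E_J,\qquad\partial_\tau\nu_I=-\Theta_{IJ}\nu_J-E_I\tr K,\label{ode1}\\
\partial_\tau c_{IJL}&=-\Theta_{IM}c_{MJL}-\Theta_{JM}c_{IML}+c_{IJM}\Theta_{ML}+E_J\Theta_{IL}-E_I\Theta_{JL}.\label{ode2}
\end{align}
At $K=\diag p$, the linear damping rates in these equations are $1-p_I$ and $1+p_L-p_I-p_J$ with $I\neq J$. Each of them is at least $2\min p_I=4\sigma$.

\step{Step 2: the high-order estimate.} All norms are taken over the slices of $\mathcal C$. Make the bootstrap assumption
\begin{equation}\label{boot}
\|K-\diag p\|_{C^1}+e^{\sigma\tau}\|(E,c,\nu)\|_{C^1}\leq\delta_1^{1/2}.
\end{equation}
The system \eqref{sym} is symmetric hyperbolic. Indeed, its principal terms contribute the divergence $2E_L(K_{IJ}\gamma_{IJL}-K_{LJ}V_J)$ to the $\tau$-derivative of $|K|^2+\frac12|\gamma|^2+|V|^2$. Adding the equation for $E$, we can write
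\[
\partial_\tau Y=\mathsf A^IE_I^i\partial_iY+\mathsf LY+\mathsf Q(Y,Y).
\]
The coefficients $\mathsf A^I$, $\mathsf L$, $\mathsf Q$ are constant. The $\mathsf A^I$ are symmetric for the inner product just described, with $|E|^2$ added.

The radius of $\mathcal C$ shrinks at the rate $\frac\sigma2e^{-\sigma\tau}$, which dominates $C|E|$ by \eqref{boot}. So the boundary flux has a favourable sign. The Moser estimates give
\begin{equation}\label{high}
\frac d{d\tau}\|Y\|_{H^k}\leq\big(|\mathsf L|+C_k\|Y\|_{C^1}\big)\|Y\|_{H^k},
\end{equation}
where $|\mathsf L|$ is independent of $k$.

Choose $k$ with $(|\mathsf L|+1)/(k-3)\leq\sigma$, and then choose $\delta_0$ small. We get $\|Y\|_{H^k}\leq C\delta_1e^{(|\mathsf L|+1)\tau}$. Interpolation between $C^1$ and $H^k\subset C^{k-2}$ yields
\[
\|Y\|_{C^2}\leq C\delta_1^{1/2}e^{\sigma\tau}.
\]

\step{Step 3: the low-order estimates.} By \eqref{boot}, the damping rates in \eqref{ode1} and \eqref{ode2} remain at least $3\sigma$ in $C^1$. Hence $\|E\|_{C^1}\leq C\delta_1e^{-3\sigma\tau}$. The terms $E\,\partial Y$ are then bounded in $C^1$ by $C\delta_1e^{-2\sigma\tau}$. It follows, first from \eqref{ode1} and \eqref{ode2} and then from \eqref{sym}, that
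\[
\|(c,\nu)\|_{C^1}\leq C\delta_1e^{-2\sigma\tau},\qquad\|\partial_\tau K\|_{C^1}\leq C\delta_1e^{-2\sigma\tau}.
\]
This improves \eqref{boot}. Also $\tr K\geq\frac12$, which gives the bound on $N$.

\step{Step 4: continuation.} Causal curves satisfy $|dy/d\tau|\leq|E|$. So the lateral boundary of $\mathcal C$ is spacelike, and the region covered lies in $D^+(\mathcal B)$. Inequality \eqref{high} holds at every order, so all derivatives stay bounded on bounded intervals of $\tau$. The lapse and the frame stay non-degenerate, by their transport equations. The solution thus extends smoothly to any finite last slice, and local existence continues it. Therefore all of $\mathcal C$ is covered.
\end{proof}

A future-inextendible causal curve starting in $\{|y|\leq\frac14\}\subset\mathcal B$ moves a coordinate distance at most $C\delta_1$. It therefore stays in $\mathcal C$ and has $\tau\to\infty$. Along it,
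\begin{equation}\label{end}
\text{length}\leq2\max_{\mathcal B}N,\qquad R=-\frac{\beta^2}{N^2}\longrightarrow-\infty .
\end{equation}
Moreover, $K/\tr K$ converges along it to a limit within $C\delta_1$ of $\diag p$.

\subsection{Proof of Theorem~\ref{thm:sing}}

\step{Step 1: choice of scale.} Fix $(v_*,\theta_*)\in\mathcal K$, and apply Proposition~\ref{prop:stab} with the exponents of this point. Choose $\delta_1\leq\delta_0$ so that $C\delta_1$ is less than both $\delta$ and $\min p_I$.

In the Kasner solution \eqref{kasner} we have $\tau=-\frac14(A^2+q^2+3)\log t'$, $K=\diag p$ and $\gamma=V=0$. Also $N<1$ at $t'=1$. Take $(z',y')/L$ as coordinates on the ball of radius $L$ in $\{t'=1\}$. Then $E=O(1/L)$. So we can fix $L\geq16$ for which $\|Y\|_{H^k}\leq\delta_1/2$.

Now consider any solution sufficiently close to \eqref{kasner} in $C^{k+3}$ on
\[
\mathcal R=\{\tfrac12\leq t'\leq2,\ |(z',y')|\leq2L\}.
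\]
The level set of its scalar field through $(1,0,0)$ is a graph close to $\{t'=1\}$. The part of this graph over the ball of radius $L$ satisfies $\|Y\|_{H^k}\leq\delta_1$, and its lapse satisfies $N\leq1$.

By Proposition~\ref{prop:blowup}, we can fix $\lambda=\lambda_j$ and $\ell=\ell_j$ so that $(\ell^{-2}g^{\theta_*},\varphi^{\theta_*}-\mathrm{const})$ is this close to \eqref{kasner}. We take $\lambda$ so small that $2\ell\leq\delta$, and that $U$ and $v$ vary by less than $\delta$ on $\{|t'|,|z'|\leq2L\}$.

\step{Step 2: passage to the true solution.} Keep the change of coordinates $(U,v,y)\mapsto(t',z',y')$ fixed. The models depend smoothly on $\theta$, so the closeness persists for $g^\theta$ with $\theta$ near $\theta_*$.

The set $\mathcal R$ is compact and independent of $a$. By Theorem~\ref{thm:exist}, for small $\eta$ and then large $a$, the closeness also holds for $(a^{-1/2}\ell^{-2}g,\varphi-\mathrm{const})$ in the stretched chart at each such $\theta$. We obtain a ball $\mathcal B_\theta\subset\mathcal M$ with $\|Y\|_{H^k}\leq\delta_1$. In the metric $g$, its lapse is at most $\ell a^{1/4}$.

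This ball is acausal. Indeed, $t'$ is monotone along causal curves, because $u$ and $v$ are. A causal curve joining two points of $\mathcal B_\theta$ would therefore stay in a thin slab about $\{t'=1\}$, and hence in $\mathcal R$. There the metric is close to \eqref{kasner} and $\mathcal B_\theta$ is a graph of small slope, so no such curve exists. Proposition~\ref{prop:stab} thus applies to $\mathcal B_\theta$.

\step{Step 3: the points of $\mathcal T$.} Let $P\in\mathcal T$, with $(v,\theta)$ in a small neighbourhood of $(v_*,\theta_*)$. For small $\eta$, the point $P$ has $y'=0$ and $|t'|,|z'|\leq\frac14$ in the chart at $\theta$. Followed to the past, the outgoing generator through $P$ meets $\mathcal B_\theta$ at a point with $y'=0$ and $|z'|\leq2\leq L/4$.

So each causal curve from $P$ continues one from the inner quarter of $\mathcal B_\theta$. Statements (i), (iii) and (iv) follow from Proposition~\ref{prop:stab} and \eqref{end}.

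Every causal curve from the initial hypersurfaces to a point of $J^+(P)$ crosses $\mathcal B_\theta$. By \eqref{uv}, the values of $u$ and $v$ on $J^+(P)$ lie between their values at $P$ and their maxima on $\mathcal B_\theta$. This proves (ii).

Finitely many of these neighbourhoods cover $\mathcal K$. We first choose $\eta$ small enough for all of them, and then choose $a_1$.

\step{Step 4: the trapped surface.} Let $\mathcal K=\{v_*\}\times\mathbb S^2$. In each stretched chart, $\mathcal T$ is $O(\ve)$-close in $C^2$ to a plane of constant $(x,v)$. In the model, the null expansions of this plane are positive multiples of $t_v/t$ and $t_x/t$. They are negative, uniformly in $\theta$. By \eqref{close}, $\mathcal T$ is trapped for large $a$. \qed

\begin{remark}
The models depend continuously on the profile, and the constants in \eqref{close} are locally uniform in it. So in Steps~2--4 the profile may vary along with $\theta$. The same $\eta$ and $a_1$ therefore give (i)--(iii), and the trapped surface, for a whole $C^\infty$ neighbourhood of the profile.
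\end{remark}

\subsection{Proof of Corollary~\ref{cor:generic}}

Let $\mathcal G$ be the set of profiles for which, for some $v_*\in(0,1)$, both $h>0$ and \eqref{crit} hold on $\{v_*\}\times\mathbb S^2$. Theorem~\ref{thm:sing} gives the conclusion for each profile in $\mathcal G$. By \eqref{convex} and dominated convergence, $A$ and $B$ depend continuously on the profile, uniformly on $\{v_*\}\times\mathbb S^2$. So $\mathcal G$ is open.

For density, let $\varsigma$ be a smooth function which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Given any profile and $s\in(0,1)$, consider
\[
\varsigma(v/s)\,(\Sigma,f)+\big(0,\ s\,e^{-1/v}\big),\qquad v>0,
\]
extended by zero for $v\leq0$. A profile vanishes to infinite order at $v=0$, so this family converges to $(\Sigma,f)$ in $C^\infty$ as $s\to0$. On $[0,s]$ it satisfies hypothesis (a) of Lemma~\ref{lem:front} in every direction. It therefore belongs to $\mathcal G$, with $v_*=s$. \qed

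\begin{thebibliography}{99}
\bibitem{An22} X.~An, A scale-critical trapped surface formation criterion: a new proof via signature for decay rates, Ann. PDE \textbf{8} (2022).
\bibitem{An24} X.~An, Naked singularity censoring with anisotropic apparent horizon, arXiv:2401.02003.
\bibitem{AL} X.~An and J.~Luk, Trapped surfaces in vacuum arising dynamically from mild incoming radiation, Adv. Theor. Math. Phys. \textbf{21} (2017).
\bibitem{BO} F.~Beyer and T.~A.~Oliynyk, Localized big bang stability for the Einstein-scalar field equations, arXiv:2112.07730.
\bibitem{BOZ} F.~Beyer, T.~A.~Oliynyk and W.~Zheng, Localized past stability of the subcritical Kasner-scalar field spacetimes, arXiv:2502.09210.
\bibitem{CCW} A.~Cabet, P.~T.~Chru\'sciel and R.~Tagne Wafo, On the characteristic initial value problem for nonlinear symmetric hyperbolic systems, including Einstein equations, Dissertationes Math. \textbf{515} (2016).
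\bibitem{CBG} Y.~Choquet-Bruhat and R.~Geroch, Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. \textbf{14} (1969).
\bibitem{Chr91} D.~Christodoulou, The formation of black holes and singularities in spherically symmetric gravitational collapse, Comm. Pure Appl. Math. \textbf{44} (1991).
\bibitem{Chr09} D.~Christodoulou, \emph{The Formation of Black Holes in General Relativity}, European Mathematical Society, 2009.
\bibitem{FRS} G.~Fournodavlos, I.~Rodnianski and J.~Speck, Stable big bang formation for Einstein's equations: the complete sub-critical regime, J. Amer. Math. Soc. \textbf{36} (2023).
\bibitem{FG} A.~Franco-Grisales, Localized formation of quiescent big bang singularities, arXiv:2604.02104.
\bibitem{Fri} H.~Friedrich, The asymptotic characteristic initial value problem for Einstein's vacuum field equations as an initial value problem for a first-order quasilinear symmetric hyperbolic system, Proc. Roy. Soc. London A \textbf{378} (1981).
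\bibitem{Hub} P.~H\"ubner, General relativistic scalar-field models and asymptotic flatness, Class. Quantum Grav. \textbf{12} (1995).
\bibitem{Jaf} E.~Y.~Jaffe, Asymptotic description of the formation of black holes from short-pulse data, arXiv:2003.05985.
\bibitem{KLR} S.~Klainerman, J.~Luk and I.~Rodnianski, A fully anisotropic mechanism for formation of trapped surfaces in vacuum, Invent. Math. \textbf{198} (2014).
\bibitem{KR} S.~Klainerman and I.~Rodnianski, On the formation of trapped surfaces, Acta Math. \textbf{208} (2012).
\bibitem{LL} J.~Li and J.~Liu, Instability of spherical naked singularities of a scalar field under gravitational perturbations, arXiv:1710.02422.
\bibitem{WLi} W.~Li, Kasner-like description of spacelike singularities in spherically symmetric spacetimes with scalar matter, arXiv:2304.04802.
\bibitem{Luk} J.~Luk, On the local existence for the characteristic initial value problem in general relativity, Int. Math. Res. Not. (2012).
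\bibitem{Pen} R.~Penrose, Gravitational collapse and space-time singularities, Phys. Rev. Lett. \textbf{14} (1965).
\bibitem{RT} M.~Reiterer and E.~Trubowitz, Strongly focused gravitational waves, Comm. Math. Phys. \textbf{307} (2011); long version arXiv:0906.3812v1.
\bibitem{Ren} A.~D.~Rendall, Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations, Proc. Roy. Soc. London A \textbf{427} (1990).
\bibitem{Rin} H.~Ringstr\"om, Existence of an asymptotic velocity and implications for the asymptotic behavior in the direction of the singularity in $T^3$-Gowdy, Comm. Pure Appl. Math. \textbf{59} (2006).
\bibitem{SW} D.~Shen and J.~Wan, Formation of trapped surfaces for the Einstein-Maxwell-charged scalar field system, arXiv:2504.19976.
\bibitem{Ste} J.~Stewart, \emph{Advanced General Relativity}, Cambridge University Press, 1991.
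\bibitem{Sze} P.~Szekeres, Colliding plane gravitational waves, J. Math. Phys. \textbf{13} (1972).
\bibitem{Yur} U.~Yurtsever, Structure of the singularities produced by colliding plane waves, Phys. Rev. D \textbf{38} (1988).
\bibitem{ZHV} P.~Zhao, D.~Hilditch and J.~A.~Valiente Kroon, Trapped surface formation for the Einstein-Scalar system, arXiv:2304.01695.
\end{thebibliography}

\end{document}
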